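\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}

\newcommand{\qed}{{\hspace*{\fill}\mbox{$\Box$}}\medskip}
\newcommand{\pf}{\noindent{\em Proof}: }
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\one}{{\bf 1}}
\newcommand{\p}{{\bf p}}
\newcommand{\Ent}{{\rm Ent}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{The threshold for long-range order in the $q$-coloring model on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for all sufficiently large $d$, the uniform proper $q$-coloring model on $\Z^d$ has a maximal-entropy Gibbs measure that breaks the symmetry among the colors if and only if $q\le 2d-1$. This is exactly the threshold of the $2d$-regular tree. We also show that $4$-colorings have long-range order in every dimension $d\ge3$. For the cubic lattice this was predicted by Banavar, Grest and Jasnow in 1980.

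Order comes from a sum rule for correlations that are reflection positive in both coordinate and diagonal hyperplanes, together with lower bounds on its remainder term. Absence of order comes from showing that Kempe chains do not percolate, using a second-order expansion of the marginals in a ball of bounded radius.
\end{abstract}

\section{Introduction}

A {\em (proper) $q$-coloring} of $\Z^d$ is a map $\chi:\Z^d\to[q]$ that gives neighboring vertices different colors. The uniform distribution on such maps is the zero-temperature antiferromagnetic Potts model. Since the graph is infinite, uniformity is expressed through {\em Gibbs measures}: those under which, given the colors outside a finite set, all proper extensions to the set are equally likely. A Gibbs measure may be frozen on a single coloring, so one restricts attention to {\em measures of maximal entropy} (MMEs). These are the measures on colorings that are invariant under a finite-index group of translations and have the largest possible entropy per vertex.

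A coloring can gain entropy by keeping some colors mainly on the even vertices and others mainly on the odd ones. The basic question is for which $q$ and $d$ this happens. For $q=3$ and large $d$ it was shown to happen by Galvin, Kahn, Randall and Sorkin \cite{GKRS} and by Peled \cite{Peled}. Peled and Spinka \cite{PS}, proving a conjecture of \cite{GKRS}, treated every $q$ when $d\ge Cq^{10}\log^2q$, and classified the MMEs in that range. In the other direction, the Gibbs measure is unique for $q>4d$ \cite{SS}, and indeed for $q>3.53d$ \cite{GMP}. Koteck\'y, Sokal and Swart \cite{KSS} suggested that the critical number of colors is roughly $2d$. The first open problem in \cite{PS} asks whether there is a critical number at all, and how it grows.

Our first two results locate the transition exactly in high dimensions.

\begin{thm}\label{thm-order}
For all sufficiently large $d$ and all $3\le q\le 2d-1$, there is a Gibbs measure of maximal entropy, invariant under translation by even vectors, under which the colors of even and of odd vertices have different distributions.
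\end{thm}

Permuting the colors then gives at least $q$ distinct Gibbs measures of maximal entropy.

\begin{thm}\label{thm-sym}
For all sufficiently large $d$ and all $q\ge 2d$, every Gibbs measure of maximal entropy is invariant under all permutations of the colors.
\end{thm}

The condition $q<2d$ is also the one under which the $2d$-regular tree has more than one Gibbs measure that is a Markov chain invariant under parity-preserving automorphisms \cite{BW}.

The method behind Theorem \ref{thm-order} reaches low dimensions as well.

\begin{thm}\label{thm-four}
The conclusion of Theorem \ref{thm-order} holds for $q=4$ and every $d\ge3$.
\end{thm}

Order for four colors on $\Z^3$ was predicted in \cite{BGJ}. Simulations \cite{YO} find five colors borderline and six disordered.

Unlike \cite{PS}, we do not describe the ordered measures further. Theorem \ref{thm-sym} also leaves open the possibility of several MMEs that are each symmetric in the colors. We do not prove the following.

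\begin{conj}
For all sufficiently large $d$ and all $q\ge2d$, the MME is unique.
\end{conj}

The proofs of order in \cite{GKRS,Peled,PS} use contours. Ours uses reflection positivity, and its leading term has the form of the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS}. Their Gaussian domination is not available for colorings. We use instead the spectral representations in the coordinate and diagonal directions, which Aizenman and Duminil-Copin \cite{ADC} combined in their sliding-scale infrared bound. Reflection positivity was applied to graph homomorphisms in \cite{CM}, and to the hard-core model in high dimensions by Hadas and Peled \cite{HP}.

The proof of Theorem \ref{thm-sym} treats Kempe chains as Ising clusters, as in \cite{WSK}, and realigns the infinite ones at no cost in entropy, as in Sheffield's cluster swapping \cite{Sheffield}. It uses the recursion of Gamarnik and Katz \cite{GK}, in a continuous form like that of \cite{MP}, to derive equations of Thouless--Anderson--Palmer type \cite{TAP}. Local uniformity estimates for colorings go back to \cite{DF}, and the square-root potential in Lemma \ref{lem-good} is familiar from recursions on trees (see e.g.\ \cite{CLMM}).

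\medskip

Sections \ref{sec-order}, \ref{sec-sym} and \ref{sec-four} derive the three theorems from three lemmas. The two main technical ones, Lemmas \ref{lem-sum} and \ref{lem-ball}, are proved in Section \ref{sec-lemmas}. The third, Lemma \ref{lem-mirror}, supplies a suitably symmetric MME and is proved in Section \ref{sec-mme}.

\section{Proof of Theorem \ref{thm-order}}\label{sec-order}

\subsection{Some notation}

Throughout, $d\ge3$ and $s=1/(2d)$. We write $|x|$ for the $\ell_1$ norm, $\Lambda_m=\{-m,\dots,m\}^d$, $\T={\mathbb R}/2\pi\Z$ and $Af(x)=s\sum_{y\sim x}f(y)$. We use three standard facts \cite{Ruelle}. The translation-invariant MMEs form a nonempty compact set. Almost every ergodic component of an MME is an MME. Every MME is a Gibbs measure (the Lanford--Ruelle theorem).

Let $g=g_d$ be the expected number of visits of simple random walk to its starting point. It decreases with $d$, and \cite{Montroll}
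\begin{equation}\label{g}
g_3=1.51638\ldots,\qquad g_4=1.239\ldots,\qquad g_d=1+s+3s^2+O(s^3).
\end{equation}

\subsection{Reformulating Theorem \ref{thm-order}}

Let $\zeta_c$, $c\in[q]$, be unit vectors with pairwise inner products $-r$, where $r=1/(q-1)$. For a translation-invariant MME $\mu$ put
$$
\phi_x=(-1)^{|x|}\zeta_{\chi(x)},\qquad G(x)=\E\langle\phi_0,\phi_x\rangle=\int_{\T^d}e^{ik\cdot x}\,dS(k).
$$
Then $G(0)=1$, $G(e_i)=r$, and $\mu(\chi(0)=\chi(x))=(1+(q-1)G(x))/q$ for even $x$.

By the ergodic theorem for even translations, the average of $\phi$ over $\Lambda_m$ converges to $\frac12\sum_c(f^{\rm even}_c-f^{\rm odd}_c)\zeta_c$, where $f^{\rm even}$ and $f^{\rm odd}$ are the one-vertex marginals of the ergodic component. The mean square of this limit is $S(\{0\})$. So for Theorems \ref{thm-order} and \ref{thm-four} it is enough to find $\mu$ with $S(\{0\})>0$.

\subsection{Preview}

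We choose $\mu$ so that $G$ is reflection positive in every coordinate and diagonal hyperplane. For such $G$ we show that $S(\{0\})$ equals $1-g(1-r)$ plus a nonnegative remainder. This settles $q\le2d-2$. For $q=2d-1$, and for $q=4$ in dimension three, $1-g(1-r)$ is negative, and we must show that the remainder makes up the difference. The source of the gain is that a vertex has more freedom when two of its neighbors have the same color.

\subsection{Mirrors}

A {\em root} is a vector $n$ of the form $e_i$ or $e_i\pm e_j$ $(i\ne j)$. A {\em mirror} is a set $L=\{x\in\Z^d:n\cdot x=j\}$ with $j\in\Z$. Reflection in $L$ is a parity-preserving automorphism $\theta$ of $\Z^d$, and no edge joins the two sides of $L$. Set
$$
\F_L=\bigcap_m\sigma\big(\chi(x):x\in L\mbox{ or }x\notin\Lambda_m\big).
$$
Under a Gibbs measure, the colorings of the two sides are independent given $\F_L$. This follows from the Gibbs property in $\Lambda_m\setminus L$ and reverse martingale convergence. Let $\p_x$ be the conditional distribution of $\chi(x)$ given $\F_L$. Call $\mu$ {\em mirror-symmetric} if $\p_x=\p_{\theta x}$ almost surely, for every $L$ and $x$.

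\begin{lemma}\label{lem-mirror}
For all $q\ge3$ and $d\ge3$ there is a translation-invariant, mirror-symmetric MME.
\end{lemma}

We fix such a $\mu$. If $L=\{n\cdot x=0\}$ and $n\cdot x,\,n\cdot y\ge0$, then
\begin{equation}\label{rp}
G(x-\theta y)=\E\big\langle\E[\phi_x|\F_L],\,\E[\phi_y|\F_L]\big\rangle ,
\end{equation}
and $G(\theta x)=G(x)$ since $\phi_0$ is $\F_L$-measurable. Call a bounded real function $G$ on $\Z^d$ {\em mirror-positive} if for every root $n$ we have $G\circ\theta=G$ and the matrix $(G(x-\theta y))_{n\cdot x,\,n\cdot y\ge0}$ is positive semidefinite. Our $G$ is mirror-positive.

\subsection{The main lemma for long-range order}

For $\beta\ge0$ let $\nu_\beta$ be the probability measure on $\T$ with density $e^{\beta\cos k}/I_0(\beta)$ relative to the uniform one. Its Fourier coefficients are the Bessel ratios $\kappa(x)=I_x(\beta)/I_0(\beta)$. Put $\tau=\kappa(1)$, which increases from $0$ to $1$, and $t=d\beta$. We pass freely between the parameters $\beta$, $\tau$ and $t$. For functions of these parameters a prime means $d/d\tau$. It is classical (see \cite{Amos}) that $\kappa(x)$ decreases in $x\ge0$ and that $\kappa(2)\le\tau^2$, whence
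\begin{equation}\label{bessel}
\dot\tau:=\frac{d\tau}{d\beta}=1-\tau^2-\frac\tau\beta\le\frac{1-\tau^2}2\le\frac\tau\beta .
\end{equation}
The return probability of continuous-time random walk at time $t$ is $P=(e^{-\beta}I_0(\beta))^d$. Thus $-dP/dt=(1-\tau)P$ is a probability density in $t$ with mean $g$. Set
$$
W(t)=\int_0^t(g-t_1)\,(-dP(t_1)).
$$
This increases until $t=g$ and then decreases to $0$, so $W\ge0$.

Given $G$, put $m_j=A^jG(0)$, $H=(1-A)^2G$, and
$$
u(\tau)=\sum_xH(x)\prod_{i=1}^d\kappa(x_i),\qquad \Phi(\tau)=-u-(1-\tau)u' .
$$
Note that $\Phi'=-(1-\tau)u''$.

\begin{lemma}\label{lem-sum}
A mirror-positive $G$ is the Fourier transform of a finite positive measure $S$, and the following hold.
\begin{itemize}
\item[(a)] $\Phi$ is nonnegative and nonincreasing, and
$$
u''\ge4d(d-1)\Big(1-\sum_{x\ge2}|\kappa'(x)|\Big)_+^2\sum_{y\in\Z^{d-2}}H(1,1,y)\prod_j\kappa(y_j)\ge0 .
$$
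\item[(b)] $\Phi(\tau)\ge(1-2\tau)^d\,\Phi(0)$ for $\tau\le1/2$.
\item[(c)] $\displaystyle m_2-m_1=\int_0^1\frac{P\,\Phi\,d\tau}{(1-\tau)^2}$ \ and \ $\displaystyle S(\{0\})=m_0-g(m_0-m_1)+\int_0^1\frac{W\Phi\,d\tau}{(1-\tau)^2}$.
\end{itemize}
\end{lemma}

For colorings $m_0=1$ and $m_1=r$, so
\begin{equation}\label{basic}
S(\{0\})\ge1-g\,\frac{q-2}{q-1}.
\end{equation}
By (\ref{g}), $g<1+1/(2d-4)$ for large $d$. This proves Theorem \ref{thm-order} for $q\le2d-2$.

\subsection{The case $q=2d-1$}

Put $a=G(e_1+e_2)$ and $b=G(2e_1)$. Both are nonnegative by (\ref{rp}), and
\begin{equation}\label{m2}
m_2=s+(1-2s)a+sb .
\end{equation}
Let $P_2=(1+(q-1)a)/q\ge1/q$ be the probability that opposite corners of a unit square have the same color. Suppose that $S(\{0\})=0$. As $d\to\infty$, uniformly for bounded $t$, we have $\tau=(1+o(1))st$, $d\tau/dt=(1+o(1))s$ and $W\to te^{-t}$.

\begin{claim}\label{cl-upper}
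$\Phi(0)=O(s^2)$ and $a=O(s^2)$.
\end{claim}

\pf Since $r=s+2s^2+O(s^3)$, Lemma \ref{lem-sum}(c) and (\ref{g}) give
$$\int W\Phi(1-\tau)^{-2}d\tau=g(1-r)-1=O(s^3).$$
By (b), the range $t\le1$ contributes $\Omega(s\,\Phi(0))$. So $\Phi(0)=O(s^2)$. Integration by parts gives $\int P(1-\tau)^{-2}d\tau=g-1$, so $m_2-r\le(g-1)\Phi(0)=O(s^3)$. Now use (\ref{m2}). \qed

\begin{claim}\label{cl-lower}
$u''\ge(1-o(1))s$, uniformly for bounded $t$.
\end{claim}

As $\Phi\ge0$, integrating $\Phi'=-(1-\tau)u''$ over $t\le K$ then gives $\Phi(0)\ge(1-o(1))Ks^2$ for each fixed $K$. For large $K$ this contradicts Claim \ref{cl-upper}, and Theorem \ref{thm-order} follows.

\medskip

\pf Let $L=\{x_1+x_2=0\}$ and $y=e_1-e_2$, so that $0$ and $y$ are the neighbors of $e_1$ in $L$. In the space of vector-valued $L^2(\mu)$ functions consider
$$
Y=\E\big[\phi_{e_1}-(A\phi)_{e_1}\,\big|\,\F_L\big],\qquad X=\one_{\{\chi(0)=\chi(y)\}}\,\phi_0 .
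$$
Let $U_e$ be the shift by a unit vector $e$ composed with a change of sign, so that $U_e\phi_x=\phi_{x+e}$. Put $M=s\sum_eU_e$, the sum over $e=\pm e_3,\dots,\pm e_d$. This is a self-adjoint contraction. By (\ref{rp}), the sum over $\Z^{d-2}$ in Lemma \ref{lem-sum}(a) equals $I_0(\beta)^{2-d}\langle Y,e^{tM}Y\rangle$. For bounded $t$ we have $I_0(\beta)^d\to1$ and $\sum_{x\ge2}|\kappa'(x)|=O(\beta)$. So by Cauchy--Schwarz,
\begin{equation}\label{cs}
u''\ge\frac{1-o(1)}{s^2}\cdot\frac{\langle Y,X\rangle^2}{\langle X,e^{-tM}X\rangle}.
\end{equation}

For the numerator, let $z\ne0,y$ be a neighbor of $e_1$. Some mirror through $e_1$ contains one of $0,y$ and exchanges the other with $z$. Conditioning on that mirror and using Jensen's inequality,
$$
\mu(\chi(0)=\chi(y)=\chi(z))\ge P_2^2\ge P_2/q .
$$
This says that $\langle\phi_z,X\rangle\ge0$. Also $\langle\phi_0,X\rangle=\langle\phi_y,X\rangle=P_2$ and $\langle\phi_{e_1},X\rangle=rP_2$. Claim \ref{cl-upper} gives $P_2=(1+o(1))s$, and so
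$$
-\langle Y,X\rangle\ge(2s-r)P_2=(1+o(1))s^2 .
$$

For the denominator, note that $\langle U_eX,U_{e'}X\rangle$ is at most the probability that $e$, $y+e$, $e'$, $y+e'$ all have the same color. If $e'=\pm e$ we bound this by $P_2$. Otherwise we condition on the mirror through $0$ that exchanges $e$ and $e'$. Given the mirror, the pair $e,y+e$ is independent of $e'$, and $\p_e=\p_{e'}$. The colors $c$ with $\p_e(c)\le2/q$ contribute at most $2P_2/q$. The others contribute at most
$$
4\,\E\sum_c(\p_e(c)-1/q)^2=4(P_2-1/q)\le4a .
$$
Hence $\|MX\|^2=O(s^2)$, and
$$
\langle X,e^{-tM}X\rangle\le\|X\|^2+e^t\|X\|\,\|MX\|=(1+o(1))s .
$$
Substituting in (\ref{cs}) proves the claim. \qed

\section{Proof of Theorem \ref{thm-sym}}\label{sec-sym}

For $q>4d$ the Gibbs measure is unique \cite{SS}, so we assume $2d\le q\le4d$ and put $\alpha=2d/q\in[1/2,1]$. In this section $a$ and $b$ are two fixed colors, and $B_R(v)=\{x:|x-v|\le R\}$.

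\subsection{Kempe chains}

A {\em chain} is a component of the set of vertices colored $a$ or $b$. Exchanging $a$ and $b$ on the finite chains that meet a given box preserves any Gibbs measure. So Theorem \ref{thm-sym} follows from the next statement.

\begin{thm}\label{thm-kempe}
For $d$ large and $2d\le q\le4d$, under every MME all chains are almost surely finite.
\end{thm}

By averaging we may assume that the MME is invariant under even translations. Obtain $\chi^+$ from $\chi$ by recoloring every infinite chain so that $a$ is on its even vertices, and $\chi^-$ so that $a$ is on its odd vertices. On a box, $\chi$ is determined by $\chi^\pm$ on the box and $\chi$ on its boundary. So the laws of $\chi^\pm$ have maximal entropy, and are Gibbs measures. Put
$$
\rho=q\sum_{v\in\{0,e_1\}}\Pr(v\mbox{ lies in an infinite chain}).
$$
We must show that $\rho=0$.

Here is the idea. Let $y_v$ be $q$ times the conditional probability that $v$ has color $a$, given the colors outside a ball around $v$. The function $y+(1+y)Ay$ has essentially the same mean at even and at odd vertices. When $q=2d$ the mean-field equation reads $Ay\approx1-\log y$, which turns this into a decreasing function of $y$. The four-cycles of the lattice lower its slope by a further $1/q$. Passing from $\chi^-$ to $\chi^+$ raises $y$ at even vertices and lowers it at odd ones, which gives a contradiction. For this to work, every error must be $o(s\rho)$, however small $\rho$ may be.

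\subsection{The main lemma for absence of order}

Fix $R\ge3$ and $\gamma>0$. An {\em instance} is a set $\Lambda\subseteq B_R(0)$ with weights $\lambda_x(c)\in[0,1]$ such that $\sum_c\lambda_x(c)\ge\gamma q$ for all $x\in\Lambda$. Let $Z$ be the sum of $\prod_x\lambda_x(\chi(x))$ over proper colorings of $\Lambda$. It is positive for large $d$, as one sees by coloring outwards from the center. Put
$$
\partial_{z,c}=\frac{\partial}{\partial\lambda_z(c)},\qquad \pi_x(c)=\partial_{x,c}\log Z,\qquad p_x(c)=\lambda_x(c)\pi_x(c),
$$
so that $p_x$ is the marginal at $x$. For a function $f$ of the instance write $f=O_*(\eta)$ if
$$
\sup|f|+\sum_{|z|=R}\ \sum_{c\in\{a,b\}}\sup|\partial_{z,c}f|=O(\eta),
$$
each supremum being taken separately over the instances under consideration.

\begin{lemma}\label{lem-ball}
For large $d$ the following hold, with constants depending only on $R$ and $\gamma$.
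\begin{itemize}
\item[(a)] $\pi_x(c)=\Theta(s)$, and $\pi_x(c)=e^{-V_x(c)}/\sum_{c'}\lambda_x(c')e^{-V_x(c')}$ for numbers $V_x(c)=\sum_{u\sim x}p_u(c)+O(s)$.
\item[(b)] If $k=|x-z|\ge1$, then $\partial_{z,c'}\log\pi_x(c)=O\big((\one_{\{c=c'\}}+s)s^k\big)$ and $(-1)^k\partial_{z,c}\log\pi_x(c)\ge-O(s^{k+1})$.
\item[(c)] If $\Lambda=B_R(0)$ and $\lambda_x\equiv1$ for $|x|<R$, then $V_0(c)=\sum_{u\sim0}p_u(c)+Q(c)/q+O_*(s^2)$, where, with $u$ and $u'$ running over unit vectors,
$$
Q(c)=q\sum_up_u(c)\Big[p_0(c)-\langle p_0,p_u\rangle+\frac12p_u(c)-\frac12\sum_{u'\perp u}p_{u'}(c)p_{u+u'}(c)\Big].
$$
\end{itemize}
\end{lemma}

\subsection{Typical boundary conditions}

Call a vertex {\em rich} if at least $q/9$ colors are absent from its neighborhood.

\begin{lemma}\label{lem-rich}
Under a Gibbs measure, given any colors outside $B_2(x)$, the vertex $x$ is rich with probability $1-e^{-\Omega(d)}$.
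\end{lemma}

\pf Suppose that at most $q$ colors are drawn independently, each uniformly from a list of size at least two. Since $1-p\ge4^{-p}$ for $p\le1/2$, convexity shows that at least $q/4$ colors are unused on average. By the bounded differences inequality, at least $q/8$ are unused except with probability $e^{-q/32}$.

Take $x=0$. Condition on all colors except those of $0$, its neighbors $u$, and the {\em corners} $u+u'$ with $u\perp u'$. The conditioning leaves each corner a list of at least $q-(2d-2)\ge2$ colors. The law of the corners is the product of the uniform measures on these lists, weighted by the number of extensions to $B_1(0)$.

Call $u$ {\em poor} if fewer than $q/9$ colors are absent from its neighbors other than $0$. Under the product measure this has probability at most $e^{-q/32}$. Each corner is adjacent to only two of the $u$'s. So by Finner's form of H\"older's inequality \cite{Finner}, any given $k$ of them are all poor with probability at most $e^{-kq/64}$. The weight is at most $q^{2d+1}$. It is at least $1$ when no $u$ is poor, an event of product probability at least $1/2$. Taking $k=\lceil\sqrt d\,\rceil$, the true probability of $k$ or more poor neighbors is at most $2q^{2d+1}(2d)^ke^{-kq/64}\le e^{-d}$.

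Given the corners and $\chi(0)$, the neighbors of $0$ are independent and uniform on their lists. Applying the first paragraph to those that are not poor completes the proof. \qed

For finite $\Lambda$ put $y_x^\Lambda(c)=q\Pr(\chi(x)=c\mid\chi\mbox{ outside }\Lambda)$. This function of $\chi$ is the same for all Gibbs measures. For the rest of this section $R=10$.

\begin{lemma}\label{lem-good}
For each $\varepsilon>0$ there is $R'>R$ with the following property for large $d$. Let $B'=B_{R'}(v)$. Given any colors outside $B_{R'+2}(v)$, with probability $1-e^{-\Omega(d)}$ we have, for all $x\in B_2(v)$ and all $c$:
\begin{itemize}
\item[(i)] every vertex of $B'$ is rich;
\item[(ii)] $|y_x^\Lambda(c)-y_x^{B'}(c)|\le s^2$ when $\Lambda$ is $B_R(v)$, $B_{R+1}(v)$, or $B_R(u)$ with $u\sim v$;
\item[(iii)] $|y_x^{B'}(c)-1|\le\varepsilon$.
\end{itemize}
\end{lemma}

\pf For any fixed $R'$ the ball $B'$ has size polynomial in $d$, so (i) follows from Lemma \ref{lem-rich}.

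For (ii), condition on the colors outside $B'$ and reveal the outer boundary of $\Lambda$ one vertex at a time. Stop if some unrevealed vertex is left with fewer than $q/9$ colors, which cannot happen when (i) holds. By Lemma \ref{lem-ball}(a),(b) with radius $R'$, revealing $w$ changes $q$ times the conditional probability of $\{\chi(x)=c\}$ by $O(\sum_{z\sim w}s^{|x-z|})=O(s^{|x-w|-1})$. Since $|x-w|\ge8$, the squares of these bounds sum to $O(s^6)$, and Azuma's inequality gives (ii).

We show that (i) implies (iii). Write $y=y^{B'}$ and $f(y)=e^{\alpha(1-y)}$. By Lemma \ref{lem-ball}(a), for $|x-v|<R'$,
$$
y_x(c)=(1+o(1))\frac{f(Ay_x(c))}{N_x},\qquad N_x=\avg_cf(Ay_x(c))\ge1,
$$
the inequality being Jensen's. In particular $y_x(c)\le3$. For $0\le w\le2$, the derivative of $\sqrt{f(w^2)}$ has modulus $\alpha we^{\alpha(1-w^2)/2}\le1-\Omega((w-1)^2)$. So the convex function $k(y)=(\sqrt y-1)^2$ satisfies $k(f(y))\le k(y)-c_0k(y)^2$ on $[0,3]$, for an absolute constant $c_0\in(0,1/2]$.

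Division by $N_x$ projects the vector $(\sqrt{f(Ay_x(c))})_c$ onto the unit ball of normalized $\ell_2$. This does not increase its distance from the constant vector $1$. Hence the maximum $h_j$ of $\avg_ck(y_x(c))$ over $|x-v|\le R'-j$ satisfies $h_{j+1}\le h_j-c_0h_j^2+o(1)$ for $j\ge1$, and $h_j=O(1/j)+o(1)$.

It follows that $N_x=1+O(\sqrt{h_j})$ for $|x-v|<R'-j$. Define $\tilde h_i$ like $h_i$, with a maximum over colors in place of the average. For $i\ge j$ we get $\tilde h_{i+1}\le\tilde h_i-c_0\tilde h_i^2+O(\sqrt{h_j})+o(1)$. Taking $j$, then $R'$, then $d$ large gives (iii). \qed

\subsection{Proof of Theorem \ref{thm-kempe}}

Let $\varepsilon$ be a small constant and let $d$ be large in terms of $\varepsilon$. Implicit constants below do not depend on $\varepsilon$. Let $\G$ be the event that (i)--(iii) hold for both $\chi^+$ and $\chi^-$, at both $v=0$ and $v=e_1$. For functions $f_v$ of the coloring put
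$$
\Delta f_v=f_v(\chi^+)-f_v(\chi^-),\qquad D(f)=\sum_{v\in\{0,e_1\}}(-1)^{|v|}\,\E[\Delta f_v;\G].
$$

Suppose that $f_v$ is bounded by a polynomial in $d$ and depends only on the colors in $B''=B_{R'+3}(0)$. Then $\Delta f_v=0$ unless some vertex adjacent to $B''$ lies in an infinite chain of the coloring restricted to $\Z^d\setminus B''$. That event is determined outside $B''$, is the same for $\chi^+$ and $\chi^-$, and has probability at most $\rho$ times a polynomial in $d$. By Lemma \ref{lem-good},
\begin{equation}\label{bad}
\E[|\Delta f_v|;\G^c]\le s^2\rho .
\end{equation}
So for such $f$ we may insert or remove $\G$ at will.

For each $v$ we work in the ball $B_R(v)$, writing $y_x(c)=y_x^{B_R(v)}(c)$ and
$$
y=y_v(a),\qquad \bar y=\avg_{u\sim v}y_u(a),\qquad \hat y=\avg_{u\perp u'}y_{v+u+u'}(a).
$$
Since $\chi^\pm$ are Gibbs, $\E\,\Delta y_x(a)$ is $(-1)^{|x|}q$ times the probability that $x$ is in an infinite chain. Thus, up to errors $O(s^2\rho)$,
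\begin{equation}\label{linear}
D(y)=\rho,\qquad D(\bar y)=-\rho,\qquad D(\hat y)=\rho .
\end{equation}

On $\G$, the colorings $\chi^\pm$ define two instances on the ball, with $\gamma=1/9$. They differ only in the weights of $a$ and $b$ at vertices $z$ with $|z-v|=R$. They differ at a given $z$ with probability at most $2d\rho/q\le\rho$, and $(-1)^{|z|}\Delta\lambda_z(a)\ge0$. We interpolate linearly between them. A function that is $O_*(\eta)$ then has $\E[|\Delta f|;\G]=O(\eta\rho)$. Lemma \ref{lem-ball}(b) gives, for $x\in B_2(v)$,
\begin{equation}\label{lip}
\E[|\Delta y_x(c)|;\G]=O\big((\one_{\{c\in\{a,b\}\}}+s)\rho\big),\qquad
\E\big[\big((-1)^{|v|}\Delta y\big)_-;\G\big]=O(s\rho).
\end{equation}
The first bound also holds for the other balls in (ii).

We evaluate $D(F)$ in two ways, where $F=\alpha y+\alpha(1+y)\bar y$.

\begin{claim}\label{cl-zero}
$D(F)=O(s^2\rho)$.
\end{claim}

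\pf By (\ref{linear}) we need only bound $D(y\bar y)$. We suppress the color $a$. By (\ref{bad}) and invariance under even translations, it is enough to show that for $u\sim0$ the mean of $\Delta(y_0^\Lambda y_u^\Lambda)$ is the same for $\Lambda=B_R(0)$ and $\Lambda=B_R(u)$, up to $O(s^2\rho)$.

Both balls lie in $B=B_{R+1}(0)$. With $h_x=y_x^\Lambda-y_x^B$, every Gibbs measure satisfies $\E\,y_0^\Lambda y_u^\Lambda=\E\,y_0^By_u^B+\E\,h_0h_u$. On $\G$ we have $|h_x(\chi^\pm)|\le2s^2$. So $\E|\Delta(h_0h_u)|=O(s^2\rho)$ by (\ref{bad}) and (\ref{lip}). \qed

\begin{claim}\label{cl-neg}
$D(F)\le\big(2(\alpha-1)-\alpha_2/q+O(\varepsilon s)\big)\rho$, where $\alpha_2=2d(2d-2)/q^2$.
\end{claim}

Since $\alpha\le1$ and $\alpha_2/q=\Omega(s)$, the two claims force $\rho=0$ when $\varepsilon$ is small. This proves Theorem \ref{thm-kempe}.

\medskip

\pf We work on $\G$, where $y_x(c)=1+O(\varepsilon)$ for $x\in B_2(v)$. Put $n=-\log\avg_ce^{-V_v(c)}$, so that $V_v(a)=n-\log y$. By Lemma \ref{lem-ball}(c),
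\begin{equation}\label{F}
F=\Psi(y,n)-\frac{(1+y)Q(a)}q+O_*(s^2),\qquad \Psi(y,n)=\alpha y+(1+y)(n-\log y).
\end{equation}
Placing $v$ at the origin, we have
$$
Q(c)=\alpha\avg_uy_u(c)\Big[y_0(c)-\avg_{c'}y_0(c')y_u(c')+\frac{y_u(c)}2\Big]-\frac{\alpha_2}2\avg_{u\perp u'}y_u(c)y_{u'}(c)y_{u+u'}(c).
$$
Thus $Q(c)=Q_0+O(\varepsilon)$, where $Q_0=(\alpha-\alpha_2)/2$. Linearizing and using (\ref{lip}) and (\ref{linear}),
$$
D(Q(a))=\alpha\big(D(y)+D(\bar y)\big)-\frac{\alpha_2}2\big(2D(\bar y)+D(\hat y)\big)+O(\varepsilon\rho)=\Big(\frac{\alpha_2}2+O(\varepsilon)\Big)\rho ,
$$
and so
\begin{equation}\label{DQ}
D\big((1+y)Q(a)\big)=(\alpha_2+Q_0+O(\varepsilon))\rho .
\end{equation}

Next we consider $n$. We have $n=\alpha+O(\varepsilon)$, and by Jensen's inequality
$$
n\le\avg_cV_v(c)=\alpha+Q_0/q+O(\varepsilon s).
$$
The mean value theorem gives $\Delta n=\avg_c(1+O(\varepsilon))\Delta V_v(c)$. The leading part $\sum_up_u(c)$ of $V_v(c)$ has a constant sum over $c$. So (\ref{lip}) gives $\E[|\avg_c\Delta V_v(c)|;\G]=O(s^2\rho)$, while $\E[\avg_c|\Delta V_v(c)|;\G]=O(s\rho)$. Hence $\E[|\Delta n|;\G]=O(\varepsilon s\rho)$.

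Finally,
$$
\partial\Psi/\partial y=\alpha+n-1-\log y-1/y\le\alpha+n-2 .
$$
On the segment joining the two values of $(y,n)$, this derivative therefore lies in $[K-O(\varepsilon),K]$, for a deterministic $K=2(\alpha-1)+Q_0/q+O(\varepsilon s)$. Consequently
$$
(-1)^{|v|}\Delta\Psi\le K(-1)^{|v|}\Delta y+O(\varepsilon)\big((-1)^{|v|}\Delta y\big)_-+O(|\Delta n|).
$$
By (\ref{linear}) and (\ref{lip}), $D(\Psi)\le(K+O(\varepsilon s))\rho$. Together with (\ref{F}) and (\ref{DQ}) this proves the claim. \qed

\section{Proof of Theorem \ref{thm-four}}\label{sec-four}

We return to the notation of Section \ref{sec-order}, with $q=4$. For $d\ge4$ we have $g<3/2$ and (\ref{basic}) suffices. So let $d=3$.

\begin{lemma}\label{lem-local}
$m_2-m_1\ge16/819$.
\end{lemma}

\pf Condition on the mirror $x_1+x_2=0$. The distribution $\p_{e_1}$ is supported on at most three colors if $\chi(0)=\chi(e_1-e_2)$, and on at most two otherwise. So $P_2=\E\sum_c\p_{e_1}(c)^2\ge P_2/3+(1-P_2)/2$. This gives $P_2\ge3/7$ and $a\ge5/21$.

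Positivity in the mirror $x_1=0$, tested on $\delta_{e_1}-\frac15\delta_0-\frac1{10}\sum_{e\in\{\pm e_2,\pm e_3\}}\delta_e$, gives
$$1.04\,b-0.72\,a+0.08-0.24\,r\ge0.$$
As $r=1/3$, this says $b\ge9a/13$. Now use (\ref{m2}). \qed

\begin{lemma}\label{lem-three}
Every mirror-positive $G$ on $\Z^3$ satisfies
$$S(\{0\})\ge m_0-g(m_0-m_1)+0.57\,(m_2-m_1).$$
\end{lemma}

The two lemmas give $S(\{0\})\ge-0.01094+0.01113>0$, which proves Theorem \ref{thm-four}.

\medskip

\pf Put $N=W-0.57P$. By Lemma \ref{lem-sum}(c) we must show that $\int N\Phi(1-\tau)^{-2}d\tau\ge0$. We have $N(0)=-0.57$ and $dN=(g+0.57-t)(-dP)$. So $N$ increases until $t=g+0.57>2.08$ and then decreases to $0$. Since $\tau\ge\frac\beta2e^{-\beta^2/4}$, the range $\tau\le0.3$ lies within $t\le2.07$.

Define $y$ by $P=(1+y)^{-6}$. By (\ref{bessel}), $d\log P/d\tau\le-6/(1+\tau)$, so $y\ge\tau$. Then $dt/dy=6/((1+y)(1-\tau))\le6/(1-y^2)$, which gives $t\le6.2y$ for $y\le0.3$. So for $\tau\le0.3$,
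$$
N(\tau)\ge-0.57+\int_0^\tau\frac{6(2.08-6.2y)}{(1+y)^7}\,dy=0.27+\frac{7.44\tau-0.84}{(1+\tau)^6}.
$$
The right side is increasing and concave on $[0,0.3]$. At $\tau=1/16$, $0.1$, $0.15$, $0.2$ it exceeds $0$, $0.21$, $0.38$, $0.48$ respectively. In particular $N\ge0$ on $[1/16,1)$.

On $[0,1/16]$ we have $N\ge-0.57(1-16\tau)$ and $0\le\Phi\le\Phi(0)$. This range contributes at least $-\frac{0.57}{32}(\frac{16}{15})^2\Phi(0)\ge-0.0203\,\Phi(0)$. The integrals of $(1-2\tau)^3(1-\tau)^{-2}$ over $[0.1,0.15]$, $[0.15,0.2]$, $[0.2,0.3]$ exceed $0.027$, $0.019$, $0.020$. By Lemma \ref{lem-sum}(b), these ranges together contribute at least $0.0224\,\Phi(0)$. \qed

\section{Proof of Lemmas \ref{lem-sum} and \ref{lem-ball}}\label{sec-lemmas}

\subsection{Proof of Lemma \ref{lem-sum}}

We use the following theorem \cite[Theorem 4.2.8]{BCR}. Let $f$ be a bounded function on an abelian semigroup with zero and involution, such that $(f(x+y^*))$ is positive semidefinite. Then $f$ is an integral of bounded characters against a finite positive measure. Here a character is a multiplicative $\psi$ with $\psi(0)=1$ and $\psi(x^*)=\overline{\psi(x)}$.

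For a root $n$ take the semigroup $\{n\cdot x\ge0\}$, with $x^*=-\theta x$. Its bounded characters are $\xi^{n\cdot x}e^{ik\cdot x}$, where $\xi\in[0,1]$ and $k\in\T^d$ is fixed by $\theta$. So $G$ is a mixture of the functions $\xi^{|n\cdot x|}e^{ik\cdot x}$. Let $\omega_\xi(v)=(1-\xi^2)/(1-2\xi\cos v+\xi^2)$ be the Poisson kernel, with $\omega_1$ the point mass $\delta$ at $0$. Then $G$ is the Fourier transform of a positive measure $S$, and for each root $n$,
\begin{equation}\label{mix}
S\mbox{ is a mixture of the laws of }k+vn,\mbox{ where }\theta k=k\mbox{ and }v\mbox{ has law }\omega_\xi .
\end{equation}
Put $\epsilon(k)=\frac1d\sum_i\cos k_i$, so that $H$ is the transform of $(1-\epsilon)^2dS$.

\begin{claim}\label{cl-abel}
$\sum_x\xi^{|x|}H(x)\to0$ as $\xi\uparrow1$.
\end{claim}

\pf Let $k=k_0+vn$ and $k'=k_0+v'n$, with $\theta k_0=k_0$ and $v,v'\in(0,\pi)$. By (\ref{mix}), as a cube $B$ shrinks to the origin,
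\begin{equation}\label{harnack}
S(k+B)\le\Big(\max_\pm\frac{1\pm\cos v'}{1\pm\cos v}+o(1)\Big)S(k'+B),
\end{equation}
locally uniformly in $k$ and $k'$. For $v\le v'$ the maximum is at most $(v'/v)^2$.

Let $\bar\pi=(\pi,\dots,\pi)$. Every $k\ne0,\bar\pi$ is moved by the reflections of $d$ linearly independent roots. Any two points $k',k''$ near $k$ are joined by $d$ short steps along these roots, so $S(k'+B)\le2S(k''+B)$ for small $B$. Averaging over $k''$ shows that $S$ has a locally bounded density away from $0$ and $\bar\pi$.

Now let $k\ne0$ be small. By symmetry assume $k_1\ge\dots\ge k_d\ge0$. Move along $e_1$ to double $k_1$. For $j=2,\dots,d$ in turn, move along $e_1-e_j$ until the $j$th coordinate vanishes. Each of these steps has $1\le v'/v\le3$. Finally move along $e_1$ to $(\pi/2,0,\dots,0)$. By (\ref{harnack}), the density of $S$ at $k$ is at most $C_d|k|^{-2}$.

So outside any neighborhood of $\bar\pi$, the measure $(1-\epsilon)^2dS$ has a bounded density that tends to $0$ at the origin. The sum in the claim is the integral of $\prod_i\omega_\xi(k_i)$ against this measure. This product concentrates at the origin and tends to $0$ uniformly near $\bar\pi$. \qed

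Fix $\xi\in(0,1)$. For even signed measures $\sigma_i$ on $\T$ define the symmetric multilinear form
$$
U(\sigma_1,\dots,\sigma_d)=\sum_x\xi^{|x|}H(x)\prod_i\hat\sigma_i(x_i).
$$
Write $\tilde\sigma$ for the density of $\sigma*\omega_\xi$.

If $n\cdot x\ge1$ then $(1-A)\delta_x$ is supported in $\{n\cdot x\ge0\}$. Hence $H(\,\cdot+2e_1)$ is positive definite on the semigroup for $n=e_1$, and $H(\,\cdot+e_1+e_2)$ on that for $n=e_1+e_2$. So there are positive measures $\eta_1,\eta_2$ with
\begin{align*}
H(x)&=\int w^{x_1-2}\prod_{j\ge2}e^{ik_jx_j}\,d\eta_1(w,k)&&(x_1\ge2),\\
H(x)&=\int z^{x_1-1}\bar z^{\,x_2-1}\prod_{j\ge3}e^{ik_jx_j}\,d\eta_2(z,k)&&(x_1,x_2\ge1),
\end{align*}
where $w\in[-1,1]$ and $z$ is in the closed unit disc. Since $H$ is even in each coordinate,
\begin{align}
U(\sigma,\sigma_2,\dots,\sigma_d)&=\int\Big(2\sum_{x\ge2}\hat\sigma(x)\xi^xw^{x-2}\Big)\prod_{j\ge2}\tilde\sigma_j(k_j)\,d\eta_1&&\mbox{if }\hat\sigma(0)=\hat\sigma(1)=0,\label{axis}\\
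U(\sigma,\sigma,\sigma_3,\dots,\sigma_d)&=4\int\Big|\sum_{x\ge1}\hat\sigma(x)\xi^xz^{x-1}\Big|^2\prod_{j\ge3}\tilde\sigma_j(k_j)\,d\eta_2&&\mbox{if }\hat\sigma(0)=0.\label{diag}
\end{align}

Call $\sigma$ {\em convex} if it gives a nonnegative integral to every continuous convex function of $c=\cos k$. This holds if $\hat\sigma(0)=\hat\sigma(1)=0$ and $\sigma$ has the sign pattern $+,-,+$ as $c$ increases: subtract from the function its chord between the sign changes. For $w\neq0$ the bracket in (\ref{axis}) is $w^{-2}\int\omega_{\xi w}\,d\sigma$, and $\omega_{\xi w}$ is convex in $c$. So the bracket is nonnegative for convex $\sigma$.

\medskip

\noindent{\em Part (a).} Write $\nu=\nu_\beta$ and $u_\xi=U(\nu,\dots,\nu)$. As $\xi\uparrow1$, $u_\xi$ and its derivatives tend to those of $u$. We have
$$
u_\xi''=d\,U(\nu'',\nu,\dots,\nu)+d(d-1)\,U(\nu',\nu',\nu,\dots,\nu).
$$
Here $\nu'=(c-\tau)\nu/\dot\tau$, and $\nu''$ is $\nu$ times a quadratic in $c$ with positive leading coefficient. As $\kappa(0)=1$ and $\kappa(1)=\tau$, the measure $\nu''$ is convex, and the first term is nonnegative. Applying (\ref{diag}) to the second, with $\kappa'(1)=1$, gives the bound on $u''$. In particular $\Phi$ is nonincreasing.

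Put $\Phi_\xi=U(\delta,\dots,\delta)-u_\xi-(1-\tau)u_\xi'$. By Claim \ref{cl-abel}, $\Phi_\xi\to\Phi$. Taylor's formula along the segment $\nu^h=(1-h)\nu+h\delta$ gives
\begin{equation}\label{taylor}
\Phi_\xi=d\,U(\sigma_\beta,\nu,\dots,\nu)+d(d-1)\int_0^1(1-h)\,U(\delta-\nu,\delta-\nu,\nu^h,\dots,\nu^h)\,dh,
\end{equation}
where, by (\ref{bessel}),
$$
\sigma_\beta=\delta-\nu-(1-\tau)\nu'=\delta-\frac{(1-\tau)(1+c)-\tau/\beta}{\dot\tau}\,\nu .
$$
This measure has the sign pattern $+,-,+$ and is convex. So both terms of (\ref{taylor}) are nonnegative, and $\Phi\ge0$.

\medskip

\noindent{\em Part (b).} We compare each term of (\ref{taylor}) with its value at $\beta=0$. The least value of the density of $\nu$ is
$$
\ell=e^{-\beta}/I_0(\beta)=1-2\kappa(1)+2\kappa(2)-\cdots\ge1-2\tau .
$$
So $\nu\ge\ell\nu_0$ and $\nu^h\ge\ell\nu_0^h$. For $|z|<1$,
$$
\Big|\sum_{x\ge1}(1-\kappa(x))z^{x-1}\Big|=\frac1{|1-z|}\Big|\sum_{x\ge1}(\kappa(x-1)-\kappa(x))z^{x-1}\Big|\ge\frac{1-2\tau}{|1-z|},
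$$
with equality at $\beta=0$. By (\ref{diag}), the second term is at least $(1-2\tau)^2\ell^{d-2}$ times its value at $\beta=0$.

By (\ref{axis}), the first term is at least $\ell^d$ times its value at $\beta=0$ provided $\sigma_\beta-\ell\sigma_0$ is convex. This measure is $(1-\ell)\delta$ plus the density $\ell f(1+c)$, where
$$
f(y)=2y-1-e^{\beta y}\,\frac{(1-\tau)y-\tau/\beta}{\dot\tau}.
$$
By (\ref{bessel}), $f(0)\ge0$. The second derivative of $f$ is $-\beta e^{\beta y}(2-3\tau+\beta(1-\tau)y)/\dot\tau$, which is negative for $y\ge0$. So the sign pattern is again $+,-,+$.

\medskip

\noindent{\em Part (c).} We have $Pu=\int(1-\epsilon)^2e^{-t(1-\epsilon)}dS$, so
$$
\int_0^\infty Pu\,dt=m_0-m_1,\qquad \int_0^\infty tPu\,dt=m_0-S(\{0\}).
$$
Also $Pu\,dt=\frac u{1-\tau}(-dP)$ and $\big(\frac u{1-\tau}\big)'=-\Phi/(1-\tau)^2$. By Fubini's theorem the two integrals equal
$$
u(0)-\int_0^1\frac{P\,\Phi\,d\tau}{(1-\tau)^2}\qquad\mbox{and}\qquad g\,u(0)-\int_0^1\frac{(W+gP)\,\Phi\,d\tau}{(1-\tau)^2}.
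$$
Since $u(0)=m_0-2m_1+m_2$, both identities follow. \qed

\subsection{Proof of Lemma \ref{lem-ball}}

For an instance $I$ and $t\in[0,1]$, obtain $I(x,c,t)$ by deleting $x$ and multiplying $\lambda_u(c)$ by $t$ for each $u\sim x$. Then $Z=\sum_c\lambda_x(c)Z^{I(x,c,0)}$, and $I(x,c,1)=I-x$. So the formula for $\pi_x$ in (a) holds with
\begin{equation}\label{rec}
V_x(c)=\log\frac{Z^{I-x}}{Z^{I(x,c,0)}}=\sum_{u\sim x}\lambda_u(c)\int_0^1\pi_u^{I(x,c,t)}(c)\,dt .
\end{equation}
Differentiating the formula for $Z$ gives, for $z\ne x$,
\begin{equation}\label{cond}
\pi_z(c')=\sum_cp_x(c)\,\pi_z^{I(x,c,0)}(c'),\qquad\mbox{omitting $c=c'$ if $z\sim x$}.
\end{equation}
Passing to $I(x,c,t)$ lowers each total weight by at most $1$. We prove every estimate for all $\gamma$ at once, so we may use the estimates for $\gamma/2$ in instances reached by at most $\gamma q/2$ such steps.

\medskip

\noindent{\em Size of $\pi$.} We show $\pi_x(c)=O(s)$ by downward induction on $|x|$. At most $R$ neighbors of $x$ are closer to the origin. Conditioning on their colors reduces us to instances in which they are absent. Then $V_x=O(1)$ by (\ref{rec}) and induction, so $\pi_x(c)=O(s)$. It follows that $V_x=O(1)$ in every instance, which gives the lower bound.

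\medskip

\noindent{\em Derivatives.} We have $\partial_{x,c'}\log\pi_x(c)=-\pi_x(c')$. For $z\ne x$ and $\partial=\partial_{z,c'}$,
\begin{align}
\partial\log\pi_x(c)&=-\partial V_x(c)+\sum_{c''}p_x(c'')\,\partial V_x(c''),\label{d1}\\
\partial V_x(c)&=\iota\int_0^1\pi_z^{I(x,c,t)}(c)\,dt+\sum_{u\sim x}\lambda_u(c)\int_0^1t^\iota\big(\pi_u(c)\,\partial\log\pi_u(c)\big)^{I(x,c,t)}dt,\label{d2}
\end{align}
where $\iota=1$ if $z\sim x$ and $c=c'$, and $\iota=0$ otherwise. Iterate these formulas $\lfloor\gamma q/2\rfloor$ times. This bounds $|\partial\log\pi_x(c)|$ by a sum over walks in $B_R(0)$ from $x$ to $z$, plus unfinished walks. Each step costs $O(s)$, and a change to any particular new color costs a further $O(s)$. After summing over colors, a finished walk of length $m$ has weight at most $(\one_{\{c=c'\}}+s)(Cs)^m$.

A vertex of the ball has at most $2R$ neighbors closer to $z$. With $k=|x-z|$, there are therefore at most $(4R)^m(2d)^{(m-k)/2}$ walks of length $m$ from $x$ to $z$. Likewise there are at most $C^md^{m/2+R}$ walks of length $m$ from $x$ in all. An unfinished walk ends in a term $\partial\log\pi_u$ that is $O(1)$, since it is a difference of at most two $\pi$'s. So the unfinished walks contribute less than any power of $s$. Summing over $m$ gives the first bound in (b).

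Since $\sum_{z\in B_R(0)}s^{|x-z|}=O(1)$, it follows that $\pi_x(c)=O_*(s)$. The norm defining $O_*$ is submultiplicative, so we may run the same iteration in this norm. The terms ending the unfinished walks are again differences of $\pi$'s. We obtain
\begin{equation}\label{star}
\partial_{z,c'}\log\pi_x(c)=O_*\big((\one_{\{c=c'\}}+s)s^k\big)\quad(k\ge1),\qquad \partial_{x,c'}\log\pi_x(c)=O_*(s).
\end{equation}
For $z\ne x$, (\ref{star}) shows that the $t$-derivative of $\pi_z^{I(x,c,t)}(c')$ is $O_*(s^2)$. With (\ref{cond}) this gives
\begin{equation}\label{stable}
\pi_z^{I(x,c,t)}(c')=\pi_z(c')+O_*(s^2),
\end{equation}
which, inserted in (\ref{rec}), completes (a).

\medskip

\noindent{\em Leading terms.} Take $c'=c$. By (\ref{star}), the sum in (\ref{d1}) is $O_*(s^{k+1})$. So is the contribution to (\ref{d2}) of the $u$ that are farther from $z$ than $x$ is. Hence, up to $O_*(s^{k+1})$,
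\begin{equation}\label{lead}
\partial_{z,c}\log\pi_x(c)=
\begin{cases}
-\pi_z(c)&\mbox{if }k=1,\\[2pt]
\displaystyle-\sum_{u\sim x,\ |u-z|=k-1}\lambda_u(c)\int_0^1\big(\pi_u(c)\,\partial_{z,c}\log\pi_u(c)\big)^{I(x,c,t)}dt&\mbox{if }k\ge2.
\end{cases}
\end{equation}
The second bound in (b) follows by induction on $k$.

\medskip

\noindent{\em Part (c).} Let $u\ne u'$ be unit vectors. Once the origin is deleted, their only common neighbor is $u+u'$ if $u\perp u'$, and they have none otherwise. By (\ref{lead}) and (\ref{stable}), in $I(0,c,t)$ the derivative $\partial_{u',c}\log\pi_u(c)$ is $p_{u+u'}(c)p_{u'}(c)+O_*(s^3)$ in the first case and $O_*(s^3)$ in the second. Here the $p$'s are those of $I$. Summing over $u'$, and using (\ref{star}) for $c'\ne c$,
\begin{align*}
\frac d{dt}\pi_u^{I(0,c,t)}(c)&=-p_u(c)^2+p_u(c)\sum_{u'\perp u}p_{u'}(c)p_{u+u'}(c)+O_*(s^3),\\
\frac d{dt}\pi_u^{I(0,c',t)}(c)&=-p_u(c)p_u(c')+O_*(s^3).
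\end{align*}
The second formula and (\ref{cond}) give
$$
\pi_u^{I-0}(c)=p_u(c)\big[1+p_0(c)-\langle p_0,p_u\rangle\big]+O_*(s^3).
$$
This is the value at $t=1$ of the integrand in (\ref{rec}), and the first formula is its derivative. Integrating and summing over $u$ gives (c). \qed

\section{Proof of Lemma \ref{lem-mirror} (measures of maximal entropy)}\label{sec-mme}

We fold an MME repeatedly along parallel mirrors. This loses no entropy, and it increases certain correlations unless the measure is already symmetric. Write $\Ent$ for Shannon entropy and $h$ for the maximal entropy per vertex.

\begin{lemma}\label{lem-ent}
For a translation-invariant MME, a mirror $L$, and a finite set $B$ strictly on one side of $L$, we have $\Ent(\chi_B\mid\F_L)\ge h|B|$.
\end{lemma}

\pf Choose a translation-invariant total order $\prec$ in which $L$ precedes $B$. The numbers $h_m=\Ent(\chi(0)\mid\chi(x):x\prec0\mbox{ or }x\notin\Lambda_m)$ increase with $m$. Let $\partial\Lambda_k$ be the outer boundary of $\Lambda_k$. By the chain rule and the Gibbs property,
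$$
|\Lambda_k|\,h_{2k}\ge\Ent(\chi_{\Lambda_k}\mid\chi_{\Z^d\setminus\Lambda_k})=\Ent(\chi_{\Lambda_k}\mid\chi_{\partial\Lambda_k})\ge\Ent(\chi_{\Lambda_k})-|\partial\Lambda_k|\log q .
$$
So $\lim h_m\ge h$. The chain rule also gives $\Ent(\chi_B\mid\F_L)\ge\sum_{x\in B}h_{m-|x|}$ for all large $m$. \qed

For $i\ge1$ let $w_i$ be $1$ at the points $\pm2ie_a$, $3$ at the points $i(\pm e_a\pm e_b)$ with $a\ne b$, and $0$ elsewhere. Put
$$
J_i(\mu)=\sum_xw_i(x)\,\mu(\chi(0)=\chi(x)).
$$
Let $K_0$ be the set of translation-invariant MMEs, and $K_i$ the set of maximizers of $J_i$ on $K_{i-1}$. By compactness there is $\mu\in\bigcap_iK_i$. We show that it is mirror-symmetric.

Fix a root $n$ and put $L_a=\{n\cdot x=a\}$. By translation invariance it is enough to treat the mirror $L_0$. Suppose that $D_x=\p_x-\p_{\theta x}$ is not almost surely zero for some $x\in L_j$, with $j\ge1$ least. Put $\ell=2j$.

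Let $(\chi_i)_{i\in\Z}$ be the Markov chain in which each $\chi_i$ has law $\mu$, and $\chi_i$ is obtained from $\chi_{i-1}$ by resampling given $\F_{L_0}$ for even $i$ and given $\F_{L_\ell}$ for odd $i$. Let $f$ fold $\Z^d$ onto $\{0\le n\cdot x\le\ell\}$ by reflections in the mirrors $L_{i\ell}$. Define
$$
\chi'(x)=\chi_i(f(x))\qquad\mbox{on the slab }i\ell\le n\cdot x\le(i+1)\ell .
$$
The definitions agree where slabs meet, and every edge lies in a slab. So $\chi'$ is a proper coloring, and its law is periodic. Let $\mu'$ be the average of the translates of this law.

Expose the slabs in order. By Lemma \ref{lem-ent}, given $\chi_{i-1},\chi_{i-2},\dots$, any finite part $B$ of $\{i\ell<n\cdot x\le(i+1)\ell\}$ has entropy at least $h|B|$. So $\mu'\in K_0$.

Now let $i\le j$. Since $w_i$ is reflection invariant, pairs within one slab make the same total contribution to $J_i(\mu')$ as to $J_i(\mu)$. Any other pair counted by $w_i$ straddles exactly one fold. Translate that fold to $L_0$ and write the pair as $x,\theta y$, with $n\cdot x,\,n\cdot y\ge1$. Under $\mu$ the two colors agree with probability $\E\langle\p_x,\p_{\theta y}\rangle$, and those of the reflected pair with probability $\E\langle\p_{\theta x},\p_y\rangle$. In $\chi'$ the probability is $\E\langle\p_x,\p_y\rangle$ at even folds and $\E\langle\p_{\theta x},\p_{\theta y}\rangle$ at odd folds. Choosing any $x_a\in L_a$, we get
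$$
J_i(\mu')-J_i(\mu)=\frac1\ell\sum_{a,b\ge1}\ \sum_{y\in L_b}w_i(\theta y-x_a)\,\E\langle D_{x_a},D_y\rangle .
$$
A nonzero term needs $a+b\le2i$ and $a,b\ge j$. So the difference vanishes for $i<j$, and $\mu'\in K_{j-1}$.

For $i=j$ only $a=b=j$ remains. The term $y=x_j$ has weight $1$ if $n$ is a coordinate vector, and there are no others. If $n$ is diagonal, this term has weight $3$ and there are two others, of weight $1$. All the $D_y$ with $y\in L_j$ have the same $L^2$ norm. In both cases
$$
J_j(\mu')-J_j(\mu)\ge\E|D_{x_j}|^2/\ell>0,
$$
which contradicts $\mu\in K_j$. \qed

\begin{thebibliography}{99}

\bibitem{ADC} M. Aizenman and H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, {\em Ann. of Math.} {\bf 194} (2021), 163--235.

\bibitem{Amos} D. Amos, Computation of modified Bessel functions and their ratios, {\em Math. Comp.} {\bf 28} (1974), 239--251.

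\bibitem{BGJ} J. Banavar, G. Grest and D. Jasnow, Ordering and phase transitions in antiferromagnetic Potts models, {\em Phys. Rev. Lett.} {\bf 45} (1980), 1424--1428.

\bibitem{BCR} C. Berg, J. Christensen and P. Ressel, {\em Harmonic Analysis on Semigroups}, Springer, 1984.

\bibitem{BW} G. Brightwell and P. Winkler, Random colorings of a Cayley tree, in {\em Contemporary Combinatorics}, Bolyai Soc. Math. Stud. {\bf 10} (2002), 247--276.

\bibitem{CM} N. Chandgotia and T. Meyerovitch, Borel subsystems and ergodic universality for compact $\Z^d$-systems via specification and beyond, arXiv:1903.05716.

\bibitem{CLMM} Z. Chen, K. Liu, N. Mani and A. Moitra, Strong spatial mixing for colorings on trees and its algorithmic applications, {\em Proc. IEEE FOCS} (2023).

\bibitem{DF} M. Dyer and A. Frieze, Randomly coloring graphs with lower bounds on girth and maximum degree, {\em Random Structures Algorithms} {\bf 23} (2003), 167--179.

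\bibitem{Finner} H. Finner, A generalization of H\"older's inequality and some probability inequalities, {\em Ann. Probab.} {\bf 20} (1992), 1893--1901.

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, {\em Commun. Math. Phys.} {\bf 50} (1976), 79--95.

\bibitem{GKRS} D. Galvin, J. Kahn, D. Randall and G. Sorkin, Phase coexistence and torpid mixing in the $3$-coloring model on $\Z^d$, {\em SIAM J. Discrete Math.} {\bf 29} (2015), 1223--1244.

\bibitem{GK} D. Gamarnik and D. Katz, Correlation decay and deterministic FPTAS for counting colorings of a graph, {\em J. Discrete Algorithms} {\bf 12} (2012), 29--47.

\bibitem{GMP} L. Goldberg, R. Martin and M. Paterson, Strong spatial mixing with fewer colors for lattice graphs, {\em SIAM J. Comput.} {\bf 35} (2005), 486--517.

\bibitem{HP} D. Hadas and R. Peled, On the critical fugacity of the hard-core model on regular bipartite graphs, arXiv:2603.27144.

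\bibitem{KSS} R. Koteck\'y, A. Sokal and J. Swart, Entropy-driven phase transition in low-temperature antiferromagnetic Potts models, {\em Commun. Math. Phys.} {\bf 330} (2014), 1339--1394.

\bibitem{MP} M. Michelen and W. Perkins, Analyticity for classical gasses via recursion, {\em Commun. Math. Phys.} {\bf 399} (2023), 367--388.

\bibitem{Montroll} E. Montroll, Random walks in multidimensional spaces, especially on periodic lattices, {\em J. Soc. Indust. Appl. Math.} {\bf 4} (1956), 241--260.

\bibitem{Peled} R. Peled, High-dimensional Lipschitz functions are typically flat, {\em Ann. Probab.} {\bf 45} (2017), 1351--1447.

\bibitem{PS} R. Peled and Y. Spinka, Rigidity of proper colorings of $\Z^d$, {\em Invent. Math.} {\bf 232} (2023), 79--162.

\bibitem{Ruelle} D. Ruelle, {\em Thermodynamic Formalism}, 2nd ed., Cambridge University Press, 2004.

\bibitem{SS} J. Salas and A. Sokal, Absence of phase transition for antiferromagnetic Potts models via the Dobrushin uniqueness theorem, {\em J. Stat. Phys.} {\bf 86} (1997), 551--579.

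\bibitem{Sheffield} S. Sheffield, Random surfaces, {\em Ast\'erisque} {\bf 304} (2005).

\bibitem{TAP} D. Thouless, P. Anderson and R. Palmer, Solution of `Solvable model of a spin glass', {\em Phil. Mag.} {\bf 35} (1977), 593--601.

\bibitem{WSK} J.-S. Wang, R. Swendsen and R. Koteck\'y, Antiferromagnetic Potts models, {\em Phys. Rev. Lett.} {\bf 63} (1989), 109--112.

\bibitem{YO} C. Yamaguchi and Y. Okabe, Three-dimensional antiferromagnetic $q$-state Potts models: application of the Wang--Landau algorithm, arXiv:cond-mat/0108540.

\end{thebibliography}
\end{document}
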